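\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Discrete Maximal Averages]{Discrete maximal averages over convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\B\subset\R^d$ be a convex body with smooth boundary of positive curvature. We study the maximal average over the lattice points within about $t^{-\theta}$ of $t\partial\B$. For $d\geqslant 50$ and an open dense set of bodies we prove the analogue of the Magyar--Stein--Wainger theorem: when $\theta=1$ the maximal operator is bounded on $\ell^p(\Z^d)$ exactly for $p>d/(d-2)$. For all bodies and all $d\geqslant 3$ we find the sharp range of $p$ when $\theta<1-2/d$. For certain ellipsoids no bound with $p<\infty$ holds when $\theta>1-1/d$.
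\end{abstract}

\maketitle

\section{Introduction}

Let $d\geqslant 3$, and let $\mathcal{C}$ be the class of compact convex bodies in $\R^d$ which have the origin in their interior and a smooth boundary of positive Gaussian curvature. If $\B\in\mathcal{C}$ has Minkowski functional $\rho$ and $\theta\geqslant 0$, we consider the shells
\begin{equation*}
\Sigma_\theta(t)=\{x\in\Z^d: |\rho(x)-t|\leqslant t^{-\theta}\}
\end{equation*}
and the maximal operator
\begin{equation*}
M_\theta f(y)=\sup_{t\geqslant 1}\frac{1}{|\Sigma_\theta(t)|}\sum_{x\in\Sigma_\theta(t)}|f(y+x)|,
\end{equation*}
where empty shells are disregarded. The problem is to determine the spaces $\ell^p(\Z^d)$ on which $M_\theta$ is bounded.

In the continuous setting the shape of $\B$ plays no role. Stein~\cite{stein} for the ball, and Greenleaf~\cite{greenleaf} for every $\B\in\mathcal{C}$, proved that
\begin{equation}
\Big\|\sup_{t>0}\int_{\partial\B}|f(\cdot+tz)|\,d\sigma(z)\Big\|_{L^p(\R^d)}\lesssim\|f\|_{L^p(\R^d)}\quad\textrm{for } p>\frac{d}{d-1}.\label{greenleaf}
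\end{equation}

The discrete theory began with the ball, for which $\Sigma_1(t)$ is a union of at most five consecutive spheres $|x|^2=n$. After work of Magyar~\cite{magyar97} on dyadic ranges of radii, Magyar, Stein, and Wainger~\cite{msw} proved a theorem which amounts to the following: if $\B$ is the unit ball and $d\geqslant 5$, then
\begin{equation}
M_1 \textrm{ is bounded on } \ell^p(\Z^d) \textrm{ if and only if } p>\frac{d}{d-2}.\label{msw}
\end{equation}
For the endpoint see Ionescu~\cite{ionescu} and the recent preprint \cite{endpoint}. Magyar~\cite{magyar02} obtained maximal and ergodic theorems for level sets of integral forms in many variables; see also Cook~\cite{cook} and Anderson, Cook, Hughes, and Kumchev~\cite{achk}. These results rest on the circle method and need a polynomial with integer coefficients.

The closest work that we know outside this setting is due to Iosevich, Langowski, Mirek, and Szarek~\cite{ilms}. They treated the sets $\lfloor|x_1|^c\rfloor+\lfloor|x_2|^c\rfloor+\lfloor|x_3|^c\rfloor=n$ with $1<c<11/10$, in the range $p>(11-4c)/(11-7c)$. There the variables separate. For a general $\B$ the size of thin shells has been studied (see Hlawka~\cite{hlawka} and Iosevich and Taylor~\cite{it}), but we are not aware of any maximal theorem with $\theta>0$.

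It is thus natural to ask whether \eqref{msw}, like \eqref{greenleaf}, holds for all curved convex hypersurfaces. We show that in high dimensions it holds for generic ones, and that it is false in general. We give $\mathcal{C}$ the $C^\infty$ topology of the functions $\rho|_{S^{d-1}}$.

\begin{theorem}\label{generic}
If $d\geqslant 50$, then \eqref{msw} holds for all $\B$ in an open dense subset of $\mathcal{C}$. This subset is also dense among the bodies symmetric about the origin.
\end{theorem}

The subset is explicit. Put $G=\rho^2$. We call $\B$ \emph{nondegenerate} if for every $x\neq 0$ there is a subspace $V\subset\R^d$ of dimension $36$ such that
\begin{equation}
\operatorname{rank}\nabla^2\big(\langle h,\nabla\rangle G\big)(x)\geqslant 36\quad\textrm{for all } h\in V\setminus\{0\}.\label{rank}
\end{equation}
Theorem \ref{generic} is a consequence of Lemma \ref{dense} and the next result, which also covers every body when the shells are somewhat thicker.

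\begin{theorem}\label{main}
Let $\B\in\mathcal{C}$, and assume that either
\begin{enumerate}[\upshape (i)]
\item $0\leqslant\theta<1-2/d$, or
\item $0\leqslant\theta\leqslant 1$ and $\B$ is nondegenerate.
\end{enumerate}
Then $M_\theta$ is bounded on $\ell^p(\Z^d)$ if and only if $p>p_\theta:=d/(d-1-\theta)$.
\end{theorem}

\begin{corollary}\label{ergodic}
Under the same hypotheses, let $\tau$ be a measure preserving action of $\Z^d$ on a probability space and let $f\in L^p$, $p>p_\theta$. Then the averages
\begin{equation*}
A_tf=\frac{1}{|\Sigma_\theta(t)|}\sum_{x\in\Sigma_\theta(t)}f\circ\tau^x
\end{equation*}
converge almost everywhere, as $t\to\infty$, to the conditional expectation $\mathbb{E}f$ of $f$ with respect to the invariant sets.
\end{corollary}

In contrast with the case of spheres \cite{magyar02}, nothing is assumed about the rational spectrum of $\tau$. Our last result shows that curvature alone does not suffice when $\theta$ is close to $1$.

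\begin{theorem}\label{counter}
For every $d\geqslant 3$ there is an ellipsoid $\B\in\mathcal{C}$, not centered at the origin, such that $M_\theta$ is unbounded on $\ell^p(\Z^d)$ for all $\theta>1-1/d$ and all $p<\infty$.
\end{theorem}

Hence the number $2/d$ in (i) is optimal up to a factor of two. We leave open the range $1-2/d\leqslant\theta\leqslant 1-1/d$ for arbitrary bodies, and we do not claim that the dimension $50$ is optimal.

We use no major arc analysis. To estimate $M_\theta$ on the indicator function of a set $E$, we enlarge the shells by an amount that depends on the density of $E$. The shells are used at their true width only when $E$ is very dense, and then a fixed power saving in an exponential sum suffices. This is why the sharp exponent can be reached without square root cancellation.

{\it Notations:} We write $e(u)=\exp(2\pi iu)$ and $\phi(u)=\int\widehat{\phi}(s)e(su)\,ds$. The symbol $|E|$ denotes the cardinality of a finite set, $|\B|$ the volume of $\B$, and $\|u\|$ the distance from $u\in\R$ to $\Z$. We put $\kappa\star f(y)=\sum_{x\in\Z^d}\kappa(x)f(y+x)$ and $b=1+\theta$. By $f\lesssim g$ we mean $|f|\leqslant Cg$, and $f\asymp g$ stands for $f\lesssim g\lesssim f$. Except in \S\ref{sec-counter}, constants may depend on $\B$, $\theta$, $p$, an arbitrarily small $\varepsilon>0$, and fixed auxiliary functions.

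The parameter $T$ is always at least $2$. We fix a smooth function $0\leqslant\chi\leqslant 1$ which equals $1$ on $\{1/2\leqslant\rho\leqslant 4\}$ and is supported in $\{1/4\leqslant\rho\leqslant 8\}$. We also fix a Schwartz function $\phi_0\geqslant 0$ with $\phi_0\geqslant 1$ on $[-5,5]$ and $\supp\widehat{\phi}_0\subset[-1,1]$.

{\it Structure of the paper:} The geometric input, including the density of nondegenerate bodies, is in \S\ref{sec-geom}. Three estimates for exponential sums are proved in \S\ref{sec-sums} and applied in \S\ref{sec-kernels} to smoothed shells. The central step is the incidence estimate of \S\ref{sec-inc}, from which Theorem \ref{main} and its corollary are deduced in \S\ref{sec-main}. The ellipsoids of Theorem \ref{counter} are constructed in \S\ref{sec-counter}. The appendix records the standard lemmas that we use.

\section{Geometric Preliminaries}\label{sec-geom}

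The function $G$ is positively homogeneous of degree two, and it is positive and smooth away from the origin. The curvature assumption says that $\nabla^2G$ is positive definite there. Conversely, any function with these properties comes from a body in $\mathcal{C}$. For all $x,h\in\R^d$ we have
\begin{equation}
\langle\nabla G(x+h)-\nabla G(x),h\rangle\gtrsim|h|^2,\qquad|\nabla G(x+h)-\nabla G(x)|\lesssim|h|.\label{convex}
\end{equation}
The Legendre transform $G^*(\eta)=\sup_x(\langle\eta,x\rangle-G(x))$ satisfies $\nabla G^*=(\nabla G)^{-1}$, so it also comes from a body in $\mathcal{C}$.

For $w\geqslant 1$, a shell of width $w$ will be represented by the weight
\begin{equation*}
\omega(x,t)=\chi(x/T)\Big(1+\frac{|G(x)-t^2|}{Tw}\Big)^{-2}.
\end{equation*}

\begin{lemma}\label{bisector}
For any $x,x'\in\Z^d$ and any real numbers $t_y$,
\begin{equation*}
\sum_{y\in\Z^d}\omega(x-y,t_y)\,\omega(x'-y,t_y)\lesssim\frac{T^dw}{w+|x-x'|}.
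\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bisector}]
Let $h=x-x'$. We may assume $w\leqslant|h|\lesssim T$. Put $g(y)=G(x-y)-G(x'-y)$. The summand vanishes unless $|x-y|\lesssim T$, and it is at most $(1+|g(y)|/(Tw))^{-2}$.

Let $\lambda\geqslant 1$. By \eqref{convex} we have $|\nabla g|\lesssim T$, so if $|g(y)|\leqslant\lambda T$ then $|g|\lesssim\lambda T$ on the unit cube about $y$. By \eqref{convex} again, $g$ is monotone on lines parallel to $h$, with derivative $\gtrsim|h|$ in absolute value. Comparing volumes, we find $O(T^d\lambda/|h|)$ lattice points with $|x-y|\lesssim T$ and $|g(y)|\leqslant\lambda T$. Now take $\lambda=2^jw$, multiply by $4^{-j}$, and sum over $j\geqslant 0$.
\end{proof}

\begin{lemma}\label{dense}
The nondegenerate bodies form an open subset of $\mathcal{C}$. If $d\geqslant 50$, they are dense in $\mathcal{C}$ and among the symmetric bodies.
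\end{lemma}

\begin{proof}[Proof of Lemma \ref{dense}]
Since the unit sphere of $V$ is compact, \eqref{rank} is stable under small changes of $G$, $x$, and $V$. Openness then follows from homogeneity and the compactness of $S^{d-1}$.

Let $\mathcal{P}$ be the space of quartic forms on $\R^d$, and put $G_P(x)=G(x)+P(x)/|x|^2$. For small $P\in\mathcal{P}$ this defines a body in $\mathcal{C}$, which is symmetric if $\B$ is. For an orthonormal pair $(x,h)$, let $q(P,x,h)$ be the restriction to $x^\perp$ of the quadratic form $\nabla^2(\langle h,\nabla\rangle G_P)(x)$.

The affine map $P\mapsto q(P,x,h)$ is onto the space of quadratic forms on $x^\perp$. Indeed, if $C$ is a cubic form on $x^\perp$ and $P(sx+u)=sC(u)$ for $u\in x^\perp$, then
\begin{equation*}
P(x+u)/|x+u|^2=C(u)+O(|u|^5),
\end{equation*}
and every quadratic form on $x^\perp$ equals $\langle h,\nabla\rangle C$ for some $C$.

The forms of rank at most $35$ in $d-1$ variables make up finitely many submanifolds of codimension at least $(d-36)(d-35)/2$. For $d\geqslant 50$ this exceeds $2d-3$, the dimension of the manifold of orthonormal pairs. Hence the triples $(P,x,h)$ with $\operatorname{rank}q\leqslant 35$ make up finitely many submanifolds of dimension less than $\dim\mathcal{P}$, and their projection to $\mathcal{P}$ has measure zero. For all other $P$, the function $G_P$ satisfies \eqref{rank} with any $36$-dimensional $V\subset x^\perp$.
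\end{proof}

\section{Estimates of Exponential Sums}\label{sec-sums}

For $\xi,v\in\R^d$ let
\begin{equation*}
S(\alpha)=S(\alpha;\xi,v)=\sum_{x\in\Z^d+v}\chi(x/T)\,e(\alpha G(x)+\langle\xi,x\rangle).
\end{equation*}
All estimates will be uniform in $\xi$ and $v$. Note that $S(\alpha;\xi,0)$ is the Fourier multiplier of the operator
\begin{equation*}
U_\alpha f(y)=\sum_{x\in\Z^d}\chi(x/T)\,e(\alpha G(x))f(y+x).
\end{equation*}
Lemma \ref{app-second} with $\Lambda=|\alpha|T^2$ gives
\begin{equation}
S(\alpha)\lesssim|\alpha|^{-d/2}+|\alpha|^{d/2}T^d.\label{basic}
\end{equation}
The first term dominates when $|\alpha|\leqslant 1/T$.

We first improve \eqref{basic} in mean square. The iteration between a body and its dual used below goes back to work on the mean square lattice point discrepancy by M\"uller~\cite{muller97} and by Iosevich, Sawyer, and Seeger~\cite{iss}; compare Huang~\cite{huang}. We give the proof because we need shifted lattices.

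\begin{proposition}\label{meansquare}
If $1\leqslant K\leqslant T$, then for every $\varepsilon>0$
\begin{equation}
\frac{T}{K}\int_{1/T\leqslant|\alpha|\leqslant K/T}|S(\alpha)|^2\,d\alpha\lesssim T^dK^{d-2+\varepsilon}.\label{ms}
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{meansquare}]
For $X\geqslant 1$ let $N_G(X)$ be the supremum over $v$ of the number of pairs $x,x'\in\Z^d+v$ with $|x|,|x'|\leqslant X$ and $|G(x)-G(x')|\leqslant 1$. Suppose that $u>0$ and
\begin{equation}
N_G(X)\lesssim X^{2d-2+u}\quad\textrm{for every body in }\mathcal{C}.\label{hyp}
\end{equation}
This is trivial for $u=2$. We show that \eqref{hyp} implies \eqref{ms} with $\varepsilon=u$, and that the latter implies \eqref{hyp} with $u/(d-1+u)\leqslant u/2$ in place of $u$. The proposition follows after finitely many repetitions.

{\bf Step 1.} By dyadic summation and complex conjugation it is enough to integrate over $K/(2T)\leqslant\alpha\leqslant K/T$. For $\alpha\asymp K/T$ the Poisson summation formula writes $S(\alpha)$ as a sum over $\eta\in\Z^d-\xi$, with unimodular coefficients independent of $\alpha$, of the integrals
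\begin{equation*}
I_\eta=T^d\int\chi(z)\,e\big(\alpha T^2(G(z)-\langle\zeta,z\rangle)\big)\,dz,\qquad\zeta=\eta/(\alpha T).
\end{equation*}
If $C$ is large and $|\eta|\notin[K/C,CK]$, integration by parts gives $I_\eta\lesssim T^d(TK+T|\eta|)^{-d-1}$. These terms contribute $O(1)$. For the remaining $\eta$, the phase $G(z)-\langle\zeta,z\rangle$ has one critical point, which is nondegenerate, with critical value $-G^*(\zeta)$. In the variable $\beta=1/\alpha\asymp T/K$, Lemma \ref{app-stat} yields
\begin{equation*}
I_\eta=(T/K)^{d/2}c_\eta(\beta)\,e(-\beta G^*(\eta)),\qquad c_\eta^{(j)}(\beta)\lesssim(K/T)^j.
\end{equation*}
We insert a smooth cut-off to $\beta\asymp T/K$, expand the square, and integrate by parts twice in $\beta$. As $T/K\geqslant 1$, the mean square of the sum of these terms is
\begin{equation*}
\lesssim(T/K)^d\sum_{|\eta|,|\eta'|\leqslant CK}(1+|G^*(\eta)-G^*(\eta')|)^{-2}.
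\end{equation*}
If $n_j$ of the points $\eta$ satisfy $j\leqslant G^*(\eta)<j+1$, the double sum is $\lesssim\sum_jn_j^2\leqslant N_{G^*}(CK)$. Thus \eqref{hyp} gives \eqref{ms} with $\varepsilon=u$.

{\bf Step 2.} For $1\leqslant K\leqslant T$, the number of pairs in $\Z^d+v$ with $T\leqslant\rho(x)\leqslant 2T$ and $|G(x)-G(x')|\leqslant 1$ is at most
\begin{equation*}
\sum_{x,x'}\chi\Big(\frac xT\Big)\chi\Big(\frac{x'}T\Big)\phi_0\Big(\frac KT(G(x)-G(x'))\Big)\lesssim\frac TK\int_{|\alpha|\leqslant K/T}|S(\alpha;0,v)|^2\,d\alpha.
\end{equation*}
On $|\alpha|\leqslant 1/T$ we use $S(\alpha)\lesssim\min(T^d,|\alpha|^{-d/2})$, and elsewhere we use Step 1. The result is
\begin{equation*}
\lesssim T^{2d-1}K^{-1}+T^dK^{d-2+u}.
\end{equation*}
With $K=T^{(d-1)/(d-1+u)}$ both terms equal $T^{2d-2+u/(d-1+u)}$. It remains to sum over dyadic $T\lesssim X$.
\end{proof}

The next two results involve the differenced sums
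\begin{equation*}
\Gamma(h)=\sum_{n\in\Z^d}\chi\Big(\frac{n+h}{T}\Big)\chi\Big(\frac nT\Big)e\big(\alpha(G(n+h)-G(n))\big),\qquad h\in\Z^d.
\end{equation*}
For $h\neq 0$ the phase equals $\alpha T|h|\Phi_h(n/T)$, where
\begin{equation*}
\Phi_h(z)=\int_0^1\big\langle h/|h|,\nabla G(z+sh/T)\big\rangle\,ds.
\end{equation*}
If $|h|\leqslant cT$ with $c$ small, the derivatives of $\Phi_h$ of each order are uniformly bounded near $\supp\chi$, and $|\nabla\Phi_h|\asymp 1$ by \eqref{convex}.

\begin{lemma}\label{local}
If $|\alpha|\geqslant 1/T$ and $f$ is supported in a cube of side $W$, then
\begin{equation*}
\|U_\alpha f\|_2\lesssim T^{d/2}(1+|\alpha|W)^{d/2}\|f\|_2.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{local}]
Divide the cube into $O((1+|\alpha|W)^d)$ pieces of diameter at most $c/|\alpha|$. By the Cauchy--Schwarz inequality it suffices to prove $\|U_\alpha f\|_2^2\lesssim T^d\|f\|_2^2$ for $f$ supported in one piece. We have
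\begin{equation*}
\|U_\alpha f\|_2^2=\sum_{x,x'}f(x)\overline{f(x')}\,\Gamma(x-x').
\end{equation*}
If $0<|h|\leqslant c/|\alpha|$ and $c$ is small, the gradient in $n$ of the phase of $\Gamma(h)$ has length at most $1/2$. Poisson summation and integration by parts then give
\begin{equation*}
\Gamma(h)\lesssim T^d(|\alpha|T|h|)^{-d-1}+\sum_{k\neq 0}T^d(T|k|)^{-d-1}\lesssim T^d|h|^{-d-1}.
\end{equation*}
Since $\Gamma(0)\lesssim T^d$, Schur's test completes the proof.
\end{proof}

Nondegeneracy enters only through the following estimate. Differencing along integer vectors close to locally favorable directions is a device of M\"uller~\cite{muller99}; see also Guo~\cite{guo}.

\begin{proposition}\label{weyl}
If $\B$ is nondegenerate and $1/T\leqslant|\alpha|\lesssim 1$, then $S(\alpha;\xi,0)\lesssim T^{d-6}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{weyl}]
Necessarily $d\geqslant 36$, so \eqref{basic} suffices if $|\alpha|\leqslant T^{-1/3}$. Assume that $|\alpha|>T^{-1/3}$ and that $T$ is large.

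Fix $z_0\in\supp\chi$. After a small perturbation, the subspace $V$ given by \eqref{rank} at $z_0$ has a basis $v_1,\ldots,v_{36}\in\Z^d$. A symmetric matrix of rank $m$ has a nonzero principal minor of order $m$. By compactness there is therefore a ball $\Omega$ about $z_0$ with the following property: for each unit vector $h\in V$, some principal minor of $\nabla^2(\langle h,\nabla\rangle G)$ of order $m\geqslant 36$ has absolute value $\gtrsim 1$ throughout $\Omega$. The same then holds for $\nabla^2\Phi_h$ whenever $h\in V$ and $0<|h|\lesssim T^{1/3}$. By a finite partition of unity we may replace $\chi$, in both $S$ and $\Gamma$, by a function supported in the concentric ball of half the radius.

Let $\mathcal{H}=\{\sum n_jv_j: n_j\in\Z,\ 0\leqslant n_j\leqslant T^{1/3}\}$, so that $|\mathcal{H}|\geqslant T^{12}$. Averaging over shifts by $\mathcal{H}$ and applying the Cauchy--Schwarz inequality, we get
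\begin{equation*}
|S(\alpha;\xi,0)|^2\lesssim T^d|\mathcal{H}|^{-2}\sum_{h',h''\in\mathcal{H}}|\Gamma(h'-h'')|.
\end{equation*}
The diagonal contributes $O(T^{2d-12})$. If $h=h'-h''\neq 0$, then $\Lambda=|\alpha|T|h|$ satisfies $T^{2/3}\leqslant\Lambda\lesssim T^{4/3}$. We apply Lemma \ref{app-second} in the $m$ variables belonging to the minor and sum trivially over the others. This gives
\begin{equation*}
\Gamma(h)\lesssim T^{d-m}\big(T^m\Lambda^{-m/2}+\Lambda^{m/2}\big)\lesssim T^{d-m/3}\leqslant T^{d-12},
\end{equation*}
and the proposition follows.
\end{proof}

\section{A Decomposition of the Kernels}\label{sec-kernels}

Let $\phi$ be a Schwartz function with $\supp\widehat{\phi}\subset[-1,1]$, and let $K,w\geqslant 1$. A smoothed shell of width $1/K$ is given by
\begin{equation*}
\chi\Big(\frac xT\Big)\phi\Big(\frac KT(G(x)-t^2)\Big)=\frac TK\int\widehat{\phi}\Big(\frac{\alpha T}{K}\Big)e(-\alpha t^2)\,\chi\Big(\frac xT\Big)e(\alpha G(x))\,d\alpha.
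\end{equation*}
Fix an even $\psi\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Inserting $\psi(\alpha Tw)$ and $1-\psi(\alpha Tw)$ into the integral, we write this function as $\kappa^0+\kappa^1$. The first part is
\begin{equation}
\kappa^0(x)=\frac{\chi(x/T)}{Kw}\Psi\Big(\frac{G(x)-t^2}{Tw}\Big),\qquad\widehat{\Psi}(s)=\widehat{\phi}\Big(\frac{s}{Kw}\Big)\psi(s).\label{low}
\end{equation}
Here $\Psi$ stays in a bounded set of Schwartz functions and $\int\Psi=\int\phi$. In particular $\kappa^0(x)\lesssim(Kw)^{-1}\omega(x,t)$. The second part has a majorant independent of $t$:
\begin{equation}
|\kappa^1\star f|\lesssim\U_{K,w}f:=\frac TK\int_{1/(Tw)\leqslant|\alpha|\leqslant K/T}|U_\alpha f|\,d\alpha.\label{high}
\end{equation}
This way of removing the supremum over $t$ is that of \cite{magyar97, msw}.

\begin{lemma}\label{l2}
We have
\begin{equation*}
\|\U_{K,w}f\|_2\lesssim T^{d/2}\big(K^{-1}w^{d/2-1}+X\big)\|f\|_2
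\end{equation*}
with each of the following values of $X$:
\begin{enumerate}[\upshape (a)]
\item $X=K^{d/2-1+\varepsilon}$, if $K\leqslant T$;
\item $X=(1+KW/T)^{d/2}$, if $f$ is supported in a cube of side $W$;
\item $X=T^{d/2-6}$, if $K\lesssim T$ and $\B$ is nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l2}]
Apply Minkowski's inequality. By \eqref{basic} and $d\geqslant 3$, the range $|\alpha|\leqslant 1/T$ contributes $\lesssim(T/K)(Tw)^{d/2-1}\|f\|_2$, which is the first term. In the remaining range, (a) follows from the Cauchy--Schwarz inequality in $\alpha$, Plancherel's theorem, and Proposition \ref{meansquare}. Parts (b) and (c) follow from Lemma \ref{local} and Proposition \ref{weyl}.
\end{proof}

From here to the end of \S\ref{sec-main} we assume the hypotheses of Theorem \ref{main}.

\begin{proposition}\label{smoothing}
Let $\phi$ be a Schwartz function with $\widehat{\phi}$ compactly supported. For large $t$ let $T$ be the power of $2$ with $T\leqslant t<2T$, let $w=T^{1/2}$, and put
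\begin{equation*}
\kappa_t(x)=t^{b-d}\chi(x/T)\,\phi\big(t^{\theta-1}(G(x)-t^2)\big).
\end{equation*}
Then $\kappa_t=\kappa_t^0+\kappa_t^1$, where both terms are supported in $\{T/4\leqslant\rho\leqslant 8T\}$ and, for some $\nu>0$,
\begin{gather}
|\kappa_t^0(x)|+w|\nabla\kappa_t^0(x)|\lesssim T^{1-d}w^{-1}\big(1+|\rho(x)-t|/w\big)^{-2},\label{k0}\\
\Big\|\sup_{T\leqslant t<2T}|\kappa_t^1\star f|\Big\|_2\lesssim T^{-\nu}\|f\|_2.\label{k1}
\end{gather}
Moreover, the sums of $\kappa_t$ and of $\kappa_t^0$ over $\Z^d$ both tend to $\frac d2|\B|\int\phi$ as $t\to\infty$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{smoothing}]
Choose $C\geqslant 2$ with $\supp\widehat{\phi}\subset[-C,C]$. Apply the decomposition above to $\phi(\cdot/C)$ with $K=CTt^{\theta-1}\in[CT^\theta/2,CT^\theta]$, and multiply by $t^{b-d}$. Then \eqref{k0} follows from \eqref{low}. By \eqref{high}, the supremum in \eqref{k1} is $\lesssim T^{b-d}\U_{CT^\theta,w}f$. Lemma \ref{l2} bounds the norm of this operator by a constant times
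\begin{equation*}
T^{-(d-2)/4}+T^{1-(1-\theta)d/2+\varepsilon}\quad\textrm{in case (i)},\qquad T^{-(d-2)/4}+T^{-4}\quad\textrm{in case (ii)}.
\end{equation*}
This proves \eqref{k1}.

Evaluating the multiplier at the origin, we get $\sum_x\kappa_t^1(x)\lesssim T^{-\nu}$. By \eqref{k0} the sum and the integral of $\kappa_t^0$ differ by $O(1/w)$. Finally, $\int g(G(x))\,dx=\frac d2|\B|\int_0^\infty g(s)s^{d/2-1}\,ds$ and $w/T\to 0$. Hence \eqref{low} gives
\begin{equation*}
\int\kappa_t^0=\frac{t^{b-d}}{Kw}\cdot\frac d2|\B|\,t^{d-2}\,Tw\cdot C\int\phi+o(1)=\frac d2|\B|\int\phi+o(1).\qedhere
\end{equation*}
\end{proof}

A lattice point lies in $\Sigma_\theta(t)$ exactly when $|t^{\theta-1}(G(x)-t^2)-t^{-b}|\leqslant 2$. For small $\varepsilon$ there are real Schwartz functions $\phi_\pm$ with compactly supported Fourier transforms such that
\begin{equation}
\phi_-\leqslant 1_{[-2+\varepsilon,2-\varepsilon]},\qquad 1_{[-2-\varepsilon,2+\varepsilon]}\leqslant\phi_+,\qquad\int\phi_\pm=4+O(\varepsilon).\label{pm}
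\end{equation}
One may take $\phi_+=g_+^2$ and $\phi_-(u)=((2-\varepsilon)^2-u^2)g_-(u)^2$, where $g_\pm$ are real, have compactly supported Fourier transforms, and approximate suitable bump functions in the Schwartz topology. Applying Proposition \ref{smoothing} to $\phi_\pm$, we obtain
\begin{equation}
|\Sigma_\theta(t)|=\big(2d|\B|+o(1)\big)t^{d-b}.\label{count}
\end{equation}

\section{An Incidence Estimate}\label{sec-inc}

We now treat one dyadic range of radii at the exponent $p_\theta$. As in Bourgain~\cite{bourgain} and Ionescu~\cite{ionescu}, the operator is split in a way that depends on the sets being tested. Here the width of the shells depends on these sets as well.

\begin{proposition}\label{incidence}
Let $E,F\subset\Z^d$ be finite, and let $t_y\in[T,2T]$ for $y\in F$. Then
\begin{equation}
\sum_{y\in F}\big|E\cap(y+\Sigma_\theta(t_y))\big|\lesssim T^{d-b+\varepsilon}|E|^{1-b/d}|F|^{b/d}.\label{inc}
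\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{incidence}]
Partition $F$ by cubes of side $T$. Each part interacts only with the points of $E$ in a concentric cube of side $O(T)$. By H\"older's inequality we may thus assume $|F|\lesssim T^d$. We may also assume that $E$ and $F$ are nonempty. Put $R=T(|E|/|F|)^{1/d}$ and, for $E'\subset E$,
\begin{equation*}
J(E')=\frac{1}{T^d|E|}\sum_{y\in F}\big|E'\cap(y+\Sigma_\theta(t_y))\big|.
\end{equation*}
Then \eqref{inc} is the inequality
\begin{equation}
J(E)\lesssim T^\varepsilon R^{-b}.\label{goal}
\end{equation}
If $R\leqslant 1$ this is clear, since $J(E)\lesssim 1$. If $R\geqslant T$, then \eqref{count} gives $J(E)\lesssim T^{d-b}R^{-d}\leqslant R^{-b}$. So let $1<R<T$.

For $x\in\Sigma_\theta(t)$ and $T\leqslant t\leqslant 2T$ we have $\chi(x/T)=1$ and $|G(x)-t^2|\leqslant 5T^{1-\theta}$. Hence $\chi(x/T)\phi_0((K/T)(G(x)-t^2))$ majorizes the indicator function of $\Sigma_\theta(t)$ for \emph{every} $K\in[1,T^\theta]$. We decompose this majorant as in \S\ref{sec-kernels} and use the Cauchy--Schwarz inequality over $F$ for the part $\kappa^1$. Since $|F|=T^dR^{-d}|E|$, Lemma \ref{l2} gives, for every $w\geqslant 1$,
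\begin{equation}
J(E')\lesssim\frac{J_w(E')}{Kw}+\Big(\frac{|E'|}{|E|}\Big)^{1/2}R^{-d/2}\big(K^{-1}w^{d/2-1}+X\big),\label{master}
\end{equation}
where
\begin{equation*}
J_w(E')=\frac{1}{T^d|E|}\sum_{y\in F}\sum_{x\in E'}\omega(x-y,t_y)\lesssim\frac{|E'|}{|E|}.
\end{equation*}

{\bf Case 1:} $\theta\leqslant 1-2/d$. Take $K=R^\theta$, $w=R$, and $X$ as in (a). Then
\begin{equation*}
J(E)\lesssim R^{-1-\theta}+T^\varepsilon R^{-\theta-(1-\theta)d/2}\lesssim T^\varepsilon R^{-b}.
\end{equation*}
In the two remaining cases $1-2/d<\theta\leqslant 1$, the body is nondegenerate, and $d\geqslant 36$.

{\bf Case 2:} $R^{d-4}\geqslant T^{d-12}$. Take $K=T^\theta$, $w=R$, and $X$ as in (c). Then
\begin{equation*}
J(E)\lesssim T^{-\theta}R^{-1}+T^{d/2-6}R^{-d/2}\leqslant R^{-b}+R^{-2}\lesssim R^{-b}.
\end{equation*}

{\bf Case 3:} $R^{d-4}<T^{d-12}$. Let $\gamma=2/(d-2)$, so that $d/2-1=1/\gamma$ and $\gamma\leqslant 1/17$. Since $8/(d-12)\geqslant 4\gamma(1+5\gamma)$ and $\theta>1-\gamma$, we have
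\begin{equation}
T\geqslant R^{1+4\gamma+20\gamma^2},\qquad T^\theta\geqslant R^{1+2\gamma}.\label{room}
\end{equation}
The second inequality shows that both values of $K$ used below lie in $[1,T^\theta]$. Put
\begin{equation*}
\Delta=R^{\gamma+\gamma^2},\qquad W=R\Delta^2,
\end{equation*}
and partition $\R^d$ into a grid of cubes of side $W$. Call a cube heavy if it contains more than $\Delta^{-2}|E|$ points of $E$. Let $E_0$ be the part of $E$ outside the heavy cubes.

For $E_0$ take $K=R^{1-\gamma}$, $w=R^{1-\gamma^2}$, and $X$ as in (a). Then
\begin{equation*}
Kw=R^2/\Delta,\qquad K^{-1}w^{d/2-1}=K^{d/2-1}=R^{d/2-2}.
\end{equation*}
Each $x\in E_0$ has $O(\Delta^{-2}|E|)$ points of $E_0$ within distance $W$, and $w/W\leqslant\Delta^{-2}$. The Cauchy--Schwarz inequality and Lemma \ref{bisector} therefore give
\begin{equation*}
J_w(E_0)^2\lesssim\frac{1}{|E|^2}\sum_{x,x'\in E_0}\frac{w}{w+|x-x'|}\lesssim\Delta^{-2}.
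\end{equation*}
Thus $J(E_0)\lesssim T^\varepsilon R^{-2}$ by \eqref{master}.

Now let $E'$ be the part of $E$ in one heavy cube. Take $K=R\Delta^\gamma$, $w=R\Delta^{-\gamma}\geqslant 1$, and $X$ as in (b). Then $Kw=R^2$ and $K^{-1}w^{d/2-1}\leqslant R^{d/2-2}/\Delta$. By \eqref{room},
\begin{equation*}
KW/T\leqslant R^{1-4\gamma-20\gamma^2+(2+\gamma)(\gamma+\gamma^2)}\leqslant R^{1-2\gamma-16\gamma^2}.
\end{equation*}
The last exponent is positive and $d/2>1/\gamma$, so $X\lesssim R^{d/2-2-16\gamma}\leqslant R^{d/2-2}/\Delta$. Since the cube is heavy, \eqref{master} yields
\begin{equation*}
J(E')\lesssim R^{-2}\frac{|E'|}{|E|}+R^{-2}\Delta^{-1}\Big(\frac{|E'|}{|E|}\Big)^{1/2}\lesssim R^{-2}\frac{|E'|}{|E|}.
\end{equation*}
We sum over the heavy cubes and add the bound for $E_0$. This gives $J(E)\lesssim T^\varepsilon R^{-2}$, and hence \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}

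If $f$ is the indicator function of the origin, the choice $t=\rho(x)$ and \eqref{count} give $M_\theta f(-x)\gtrsim|x|^{b-d}$ for large $x$. So the condition $p>p_\theta$ is necessary.

For the converse, note that $p_\theta<2$ and that $M_\theta$ is a contraction on $\ell^\infty$. By interpolation it suffices to consider $p_\theta<p<2$. A bounded range of $t$ involves only finitely many translates of $f$. Let $\kappa_t$ be as in Proposition \ref{smoothing} with $\phi=\phi_0$, and let $T_0$ be a large power of $2$. By \eqref{count} we need only bound
\begin{equation*}
\sup_{t\geqslant T_0}|\kappa_t^0\star f|\quad\textrm{and}\quad\sum_{T=2^j\geqslant T_0}\mathcal{R}_Tf,\quad\textrm{where }\ \mathcal{R}_Tf=\sup_{T\leqslant t<2T}|\kappa_t^1\star f|.
\end{equation*}

Extend $|f|$ to a function $\tilde f$ on $\R^d$ which is constant on the unit cube about each lattice point. If $z$ lies in the cube about $y$, then \eqref{k0} and polar coordinates give
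\begin{align*}
|\kappa_t^0\star f(y)|&\lesssim T^{1-d}w^{-1}\int_{\rho(u)\leqslant 9T}\big(1+|\rho(u)-t|/w\big)^{-2}\tilde f(z+u)\,du\\
&\lesssim\sup_{s>0}\int_{\partial\B}\tilde f(z+su)\,d\sigma(u).
\end{align*}
By \eqref{greenleaf}, the first operator is bounded on $\ell^p$ for all $p>d/(d-1)$.

For the second, define
\begin{equation*}
\mathcal{M}_Tf(y)=T^{b-d}\sup_{T\leqslant t\leqslant 2T}\sum_{x\in\Sigma_\theta(t)}|f(y+x)|.
\end{equation*}
Proposition \ref{incidence}, applied with $F=\{\mathcal{M}_T1_E>\lambda\}$, shows that $\mathcal{M}_T$ is of restricted weak type $(p_\theta,p_\theta)$ with constant $O(T^\varepsilon)$. The lattice points with $T/4\leqslant\rho\leqslant 8T$ are covered by the shells $\Sigma_\theta(s_j)$, where $s_j=t+j(8T)^{-\theta}\in[T/4,8T]$ and $j\in\Z$. On $\Sigma_\theta(s_j)$ we have
\begin{equation*}
|\kappa_t^1|\leqslant|\kappa_t|+|\kappa_t^0|\lesssim T^{b-d}\Big((1+|j|)^{-2}+\frac{1}{T^\theta w}\Big(1+\frac{|j|}{T^\theta w}\Big)^{-2}\Big).
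\end{equation*}
Summing over $j$ gives $\mathcal{R}_Tf\lesssim\sum_{i=-2}^{2}\mathcal{M}_{2^iT}f$. Thus $\mathcal{R}_T$ satisfies the same restricted weak type bound. We interpolate with \eqref{k1} by the Marcinkiewicz theorem \cite[Theorem 1.4.19]{grafakos}, taking $\varepsilon$ small in terms of $p$. This gives $\|\mathcal{R}_Tf\|_p\lesssim T^{-\nu'}\|f\|_p$ with $\nu'>0$, which is summable over dyadic $T$. The theorem is proved. \qed

\begin{proof}[Proof of Corollary \ref{ergodic}]
By Calder\'on's transference principle \cite{calderon}, the maximal inequalities above hold for the action $\tau$. In view of Theorem \ref{main} it is therefore enough to treat $0\leqslant f\leqslant 1$.

Apply Proposition \ref{smoothing} to the function $\phi_+$ of \eqref{pm}, and write $\kappa f=\sum_x\kappa(x)f\circ\tau^x$. By \eqref{k1}, $\kappa_t^1f\to 0$ almost everywhere. We also have
\begin{equation*}
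\kappa_t^0g\to\frac d2|\B|\Big(\int\phi_+\Big)\mathbb{E}g\quad\textrm{almost everywhere}
\end{equation*}
for all $g\in L^2$. For invariant $g$ this is the last assertion of Proposition \ref{smoothing}. If $g=g_1\circ\tau^{e_j}-g_1$ with $g_1$ bounded, then $\kappa_t^0g\lesssim 1/w$ by \eqref{k0}. Such functions span a dense subspace of $L^2$, and the maximal inequality for $\kappa_t^0$, whose proof applies to any $\phi$, gives the general case.

Together with \eqref{count} this shows that $\limsup A_tf\leqslant(1+O(\varepsilon))\mathbb{E}f$ almost everywhere. Let $\varepsilon\to 0$, and apply the same argument to $1-f$.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{sec-counter}

We construct sets of small density which contain a whole shell about every point of a large ball. In this section implicit constants depend only on $d$ unless otherwise indicated.

Put $n=d-1$ and write $x=(x',x_d)$. Let $\mathbf{J}$ be the $n\times n$ matrix whose $(i,j)$ entry is $1$ if $|i-j|=1$ and $0$ otherwise. To a parameter $(s,\beta,\lambda)$ in $\Pi=[0,1/4]\times[0,1]^n\times[1,2]$ we attach
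\begin{gather*}
z(x)=x_d+\langle\beta,x'\rangle,\qquad Q(x)=\langle(\mathbf{I}+s\mathbf{J})^{-1}x',x'\rangle+z(x)^2,\\
P_t(x)=Q(x)+tz(x)-\lambda t^2,
\end{gather*}
and the ellipsoid $\B=\{P_1\leqslant 0\}\in\mathcal{C}$. Its Minkowski functional satisfies $\rho(x)\asymp|x|$ and
\begin{equation}
P_t(x)=\lambda(\rho(x)-t)(\rho(-x)+t).\label{factor}
\end{equation}

\begin{lemma}\label{greedy}
For every $t\geqslant 1$ there is an $x\in\Z^d$ with $P_t(x)\lesssim t^{2^{1-d}}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{greedy}]
Completing squares, write $P_t(x)=\sum_{i=1}^dc_i(x_i-l_i)^2-r_0$. Here $c_i\asymp 1$, $r_0\asymp t^2$, and $l_i$ depends only on $t$ and $x_1,\ldots,x_{i-1}$. Choose successively
\begin{equation*}
x_i=\big\lfloor l_i+(\max(r_{i-1},0)/c_i)^{1/2}\big\rfloor,\qquad r_i=r_{i-1}-c_i(x_i-l_i)^2.
\end{equation*}
By induction $r_i\geqslant-O(1)$ and $r_i\lesssim 1+|r_{i-1}|^{1/2}$. Hence $r_d\lesssim t^{2^{1-d}}$.
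\end{proof}

Let $a$ and $N$ be positive integers. We call a parameter \emph{$(a,N)$-special} if $s=c/a$ with $c$ an integer coprime to $a$ and if, with
\begin{equation*}
\mathbf{D}=a\mathbf{I}+c\mathbf{J},\qquad m_0=\det\mathbf{D}\asymp a^n,\qquad q=2a,
\end{equation*}
the vector $\beta$ generates the group $\mathbf{D}^{-1}\Z^n/\Z^n$ and $\lambda qm_0^2\in\Z+1/N$.

\begin{lemma}\label{special}
For any $N$ and $a_0$, the parameters that are $(a,N)$-special for some $a\geqslant a_0$ are dense in $\Pi$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{special}]
Let $(s_*,\beta_*,\lambda_*)$ be an interior point of $\Pi$. Take a large prime $a$ and let $c$ be an integer nearest to $as_*$.

The group $\Z^n/\mathbf{D}\Z^n$ has order $m_0$, and we claim that $e_1$ generates it. Its quotient by $e_1$ is given by the relations $ce_{i-1}+ae_i+ce_{i+1}=0$ for $1\leqslant i\leqslant n$, where $e_0=e_1=e_{n+1}=0$. Modulo a prime not dividing $c$, these relations force $e_2,e_3,\ldots$ to vanish in turn. Modulo a prime dividing $c$ they read $ae_i=0$, with $a$ invertible. So the quotient is trivial, as claimed.

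Choose $v\in\Z^n$ within $O(1)$ of $\mathbf{D}\beta_*$. By the sieve of Eratosthenes, every interval of length $C_\varepsilon m_0^\varepsilon$ contains an integer coprime to $m_0$. Thus $v+je_1$ is a generator for some $j\lesssim a^{1/2}$. Since $\mathbf{D}^{-1}$ has norm at most $2/a$, the vector $\beta=\mathbf{D}^{-1}(v+je_1)$ is within $O(a^{-1/2})$ of $\beta_*$. Finally, the admissible values of $\lambda$ have spacing $1/(qm_0^2)$, which tends to zero as $a\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Fix $0<\delta<1/10$, and let $N=q_0(\delta)$ be given by Lemma \ref{app-weyl}. Consider an $(a,N)$-special parameter with $a$ large in terms of $\delta$. Put $T=Nqm_0\asymp Nq^d$.

{\bf Step 1.} Let $F=\{y\in\Z^d:|y|\leqslant T/(4d)\}$, so that $|F|\asymp T^d$ and $|z(y)|\leqslant T/4$ on $F$. Let $y\in F$ and $t=2z(y)+qm$ with $m\in\Z$. Since $2(\mathbf{I}+s\mathbf{J})^{-1}=q\mathbf{D}^{-1}$, expanding $P_t(x-y)$ gives
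\begin{equation*}
P_t(x-y)=Q(x)+q\langle x',m\beta-\mathbf{D}^{-1}y'\rangle+qmx_d+P_t(-y).
\end{equation*}
There is an integer $m_y\in[0,m_0)$ with $m_y\beta-\mathbf{D}^{-1}y'\in\Z^n$. If $m=m_y+jm_0$ and $N\leqslant j<2N$, then $t\asymp T$ and
\begin{equation}
Q(x)\equiv P_t(x-y)-P_t(-y)\pmod q\quad\textrm{for all }x\in\Z^d.\label{cong}
\end{equation}
As a function of $j$, the number $P_t(-y)/q$ is a quadratic polynomial with leading coefficient $-\lambda qm_0^2\in\Z-1/N$. By Lemma \ref{app-weyl} we can fix $j$, and with it $t=t(y)$, so that
\begin{equation}
\|P_t(-y)/q\|\leqslant\delta.\label{const}
\end{equation}

{\bf Step 2.} Let $C$ be a large constant. Mark with a tilde the objects attached to a second parameter, which is so close to the first that
\begin{equation*}
|\widetilde{P}_t(u)-P_t(u)|\leqslant 1\quad\textrm{whenever }|t|,|u|\leqslant CT.
\end{equation*}
Let $\theta\geqslant 1-1/d+\delta$, $y\in F$, and $t=t(y)$. By Lemma \ref{greedy} and \eqref{factor}, there is a lattice point at which the value $t'$ of $\tilde\rho$ satisfies $t'-t\lesssim T^{2^{1-d}-1}$. The shell $\widetilde{\Sigma}_\theta(t')$ is then nonempty. By \eqref{factor} again, each of its points $u$ satisfies
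\begin{equation*}
P_t(u)\lesssim T^{2^{1-d}}+T^{1/d-\delta}.
\end{equation*}
Since $2^{1-d}<1/d$ for $d\geqslant 3$, we have $|P_t(u)|\leqslant\delta q$ once $a$ is large. By \eqref{cong} and \eqref{const},
\begin{equation*}
y+\widetilde{\Sigma}_\theta(t')\subset E:=\{x\in\Z^d:|x|\leqslant CT,\ \|Q(x)/q\|\leqslant 2\delta\}.
\end{equation*}
Therefore $\widetilde{M}_\theta1_E=1$ on $F$.

For fixed $x'$, the function $Q(x)/q$ is quadratic in $x_d$ with leading coefficient $1/q$. So Lemma \ref{app-weyl} gives $|E|\lesssim\delta T^d$ for large $a$. With a constant $c_d>0$ we conclude that
\begin{equation}
\|\widetilde{M}_\theta\|_{\ell^p\to\ell^p}\geqslant(c_d/\delta)^{1/p}\quad\textrm{for all }p<\infty\textrm{ and }\theta\geqslant 1-1/d+\delta.\label{lower}
\end{equation}

{\bf Step 3.} By Lemma \ref{special}, the parameters satisfying \eqref{lower} contain a dense open subset of $\Pi$. By Baire's theorem some parameter satisfies \eqref{lower} along a sequence $\delta\to 0$. Its ellipsoid has the required property.
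\end{proof}

\begin{remark}
The failure is not caused by shells of abnormal size. If $d\geqslant 9$, Bentkus and G\"otze~\cite{bg} proved that the lattice point remainder of any ellipsoid is $O(t^{d-2})$, uniformly under translations. In those dimensions \eqref{count} therefore holds for our examples for all $\theta<1$.
\end{remark}

\appendix
\section{Standard Lemmas}

The first lemma is the method of stationary phase with parameters; see Sogge~\cite[\S 1.1]{sogge}.

\begin{lemma}\label{app-stat}
Let $\Omega\subset\R^m$ be open and $g\in C_0^\infty(\Omega)$. Let $\Phi(z,\zeta)$ be real and smooth, and suppose that for each $\zeta$ it has exactly one critical point $z(\zeta)\in\Omega$, which is nondegenerate. Then
\begin{equation*}
\int g(z)e(\Lambda\Phi(z,\zeta))\,dz=\Lambda^{-m/2}e\big(\Lambda\Phi(z(\zeta),\zeta)\big)c(\zeta,\Lambda),
\end{equation*}
where each $\partial_\zeta^\mu(\Lambda\partial_\Lambda)^jc$ is bounded for $\Lambda\gtrsim 1$ and $\zeta$ in a compact set.
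\end{lemma}

The second is van der Corput's second derivative test in $m$ variables.

\begin{lemma}\label{app-second}
Let $\Omega\subset\R^m$ be open and bounded and $g\in C_0^\infty(\Omega)$. Let $\Phi$ be real and smooth on $\Omega$, with bounded derivatives and $|\det\nabla^2\Phi|\geqslant c>0$. Then for $\Lambda>0$ and $\xi,v\in\R^m$
\begin{equation*}
\sum_{x\in\Z^m+v}g(x/T)\,e\big(\Lambda\Phi(x/T)+\langle\xi,x\rangle\big)\lesssim T^m\Lambda^{-m/2}+\Lambda^{m/2}.
\end{equation*}
The constant depends only on $m$, $c$, the diameter of $\Omega$, the distance from $\supp g$ to $\partial\Omega$, and bounds for finitely many derivatives of $g$ and $\Phi$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{app-second}]
We may assume $\Lambda\geqslant 1$. Poisson summation leads to the integrals $T^m\int g(z)e(\Lambda\Phi(z)-T\langle\eta,z\rangle)\,dz$ with $\eta\in\Z^m-\xi$. Each is $O(T^m\Lambda^{-m/2})$ by stationary phase. Those with $|\eta|\geqslant C(1+\Lambda/T)$ are $O(T^m(T|\eta|)^{-m-1})$ by integration by parts, and contribute $O(1)$. There are $O((1+\Lambda/T)^m)$ others.
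\end{proof}

The third is a form of Weyl's equidistribution theorem.

\begin{lemma}\label{app-weyl}
For $0<\delta<1/4$ there is an integer $q_0(\delta)$ with the following property. Let $q\geqslant q_0(\delta)$ be an integer, and let $g$ be a real quadratic polynomial with leading coefficient in $\Z\pm 1/q$. Then among any $q$ consecutive integers $j$, the number with $\|g(j)\|\leqslant\delta$ lies between $\delta q$ and $3\delta q$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{app-weyl}]
For each integer $k\neq 0$, Weyl differencing gives
\begin{equation*}
\Big|\sum_je(kg(j))\Big|^2\lesssim\sum_{|h|<q}\min\big(q,\|2kh/q\|^{-1}\big)\lesssim_kq\log q,
\end{equation*}
uniformly in the lower coefficients of $g$. Now apply the Erd\H{o}s--Tur\'an inequality.
\end{proof}

\end{document}
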